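\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[The optimal stable range]{The optimal stable range for the rational cohomology of $\GL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 17$ we determine the first degree in which the rational cohomology of $\GL_n(\Z)$ differs from Borel's stable cohomology. It is $2n-5$ for odd $n$ and $2n-4$ for even $n$. We also prove a sharp vanishing theorem with algebraic coefficients, and compute the Betti numbers of $\SL_n(\Z)$ through degree $2n-6$. The proof combines Franke's filtration of the space of automorphic forms with a parity constraint that is special to level one.
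\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

In 1974 Borel \cite{Bo} computed the rational cohomology of $\GL_n(\Z)$ in degrees up to about $n/4$, and deduced the ranks of the $K$-groups of $\Z$. Since then, the question of how far his answer remains valid has been approached from two sides. Topological methods give stability up to about $n/2$ with integral coefficients \cite{vdK}, and up to about $2n/3$ and then $n$ after inverting $2$ (\cite{KMP}, \cite{BMS}). Harmonic analysis gives the range $q\leq n-2$ for all congruence subgroups and all algebraic coefficients (\cite{LSun}, \cite{BS}). Both approaches thus arrive at slope one. For $\SL_n(\Z)$ with $n$ even this is the truth, since unstable classes occur in degree $n-1$ (\cite{Fr2}, \cite{Br}, \cite{GG}). For $\GL_n(\Z)$ itself, as far as we know, neither a better slope nor a matching obstruction has been found. In this paper we find both.

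Recall that $H^*(\GL_\infty(\Z),\Q)$ is an exterior algebra with one generator in each of the degrees $5,9,13,\dots$. We consider the restriction map
\[
\rho_n^q\colon H^q(\GL_\infty(\Z),\Q)\to H^q(\GL_n(\Z),\Q).
\]
Let $S_k$ be the space of cusp forms of weight $k$ for $\SL_2(\Z)$. It is nonzero exactly when $k$ is even and $k=12$ or $k\geq16$.

\begin{theorem}\label{thm: main}
Let $n\geq 11$.

(i) The map $\rho_n^q$ is bijective for $q\leq 2n-6$ and injective for $q\leq 2n-4$.

(ii) The cokernel of $\rho_n^{2n-5}$ has dimension $\dim S_{n-1}$. In particular it vanishes for even $n$.

(iii) The cokernel of $\rho_n^{2n-4}$ has dimension at least $\dim S_n\cdot\dim S_{n-2}$.

\noindent
Hence, for $n\geq 17$, the least $q$ for which $\rho_n^q$ is not bijective is $2n-5$ if $n$ is odd and $2n-4$ if $n$ is even.
\end{theorem}

Thus rational homological stability for $\GL_n(\Z)$ has slope exactly two, and elliptic cusp forms mark its end.

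With nontrivial coefficients the stable cohomology is zero. Here the range can be much longer, and we can compute the group at its edge.

\begin{theorem}\label{thm: twisted}
Let $V$ be an irreducible algebraic representation of $\GL_n(\C)$ with highest weight $\lambda\neq0$. Let $\kappa$ be the least even integer such that $\lambda$ has at most $\kappa$ positive entries and at most $\kappa$ negative entries. Assume $n\geq 6\kappa-1$ and put
\[
N=\kappa n-\kappa(3\kappa-1)/2 .
\]
Then $H^q(\GL_n(\Z),V)=0$ for $q<N$. If
\begin{equation}\label{eqn: shape}
\lambda=(\underbrace{c,\dots,c}_{\kappa},0,\dots,0,\underbrace{-c',\dots,-c'}_{\kappa}),\qquad c,c'\geq0,
\end{equation}
then $H^N(\GL_n(\Z),V)\simeq S_{n-\kappa+1+c+c'}$. For all other $\lambda$ we have $H^N(\GL_n(\Z),V)=0$.
\end{theorem}

The bound $N$ does not depend on the size of the entries of $\lambda$. For each admissible pair $(\kappa,n)$ it is attained by infinitely many $\lambda$.

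For odd $n$ the groups $\SL_n(\Z)$ and $\GL_n(\Z)$ have the same rational cohomology. For even $n$ we obtain the following. Let $i_q=\dim H^q(\GL_\infty(\Z),\Q)$, with $i_q=0$ for $q<0$.

\begin{theorem}\label{thm: SL}
Let $n\geq12$ be even and $q\leq 2n-6$. Then
\[
\dim H^q(\SL_n(\Z),\Q)=i_q+(1+\dim S_n)\, i_{q-n+1}.
\]
\end{theorem}

The optimal slope is also two over the ring of integers of any other number field (Proposition \ref{prop: rings}). For fields with at least two archimedean places this is essentially contained in \cite{BS}, so the new case is that of imaginary quadratic fields.

Let us describe the method. By the work of Franke \cite{Fr1} and M{\oe}glin--Waldspurger \cite{MW}, the cohomology is assembled from pieces indexed by lists $(\pi_1,b_1),\dots,(\pi_h,b_h)$, where the $\pi_i$ are cuspidal representations of level one. We bound the degree of each piece by counting inversions of a permutation. In low degree, the list must contain a character of a large block $\GL_b$, with $b$ close to $n$. The inversions that involve this block contribute $\nu b$ to the degree, for some integer $\nu$. The case $\nu=1$ is responsible for slope one. Now the matrix $\mathrm{diag}(-1,1,\dots,1)$ of $\GL_b(\Z)$ acts on the coefficients of the block by $(-1)^\nu$, and at level one there is no odd Dirichlet character to cancel this sign. For odd $\nu$ the class must therefore be divisible by the Euler class of the block, which costs a further $b$ degrees. So only even slopes occur.

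Several ingredients come from earlier work. The estimate by half of the roots in Lemma \ref{lem: cells} (1) is that of Li and Schwermer \cite{LSch}. The use of Franke's filtration to control low degrees appears in \cite{Gr} and \cite{LSun}. Franke \cite{Fr2} gave a topological model for the summand on which the Hecke operators act as on constants, and Brown \cite{Br} proved that products of Borel classes stay nonzero far beyond the stable range. These two papers bear on the injectivity in Theorem \ref{thm: main} (i); the main point there is surjectivity. Grbac and Grobner \cite{GG} obtained nonvanishing results for $\SL_n(\Z)$ in degrees $n-1$ and $n$ from unramified Eisenstein series.

In \S\ref{sec: automorphic} we put Franke's theorem into combinatorial form. The degree estimate is proved in \S\ref{sec: estimate}. We deduce Theorems \ref{thm: main} and \ref{thm: twisted} in \S\ref{sec: first}, and Theorem \ref{thm: SL} in \S\ref{sec: SL}. Appendix \ref{sec: rings} treats other number rings.

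From now on cohomology has complex coefficients. A \emph{run of length $b$} is a set of real numbers of the form $\{x,x+1,\dots,x+b-1\}$.

\section{Cohomology and automorphic forms}\label{sec: automorphic}

This section reduces the problem to a count of inversions. With a view to the appendix, we work over a number field $F$ with ring of integers $\cO$ and adele ring $\mathbb{A}$.

\subsection{Invariant forms}\label{ssec: invariant}

Put $F_\infty=F\otimes\R$. Let $\mathfrak{g}_m$ be the Lie algebra of
\[
\{g\in\GL_m(F_\infty)\;:\;|N_{F/\Q}\det g|=1\},
\]
and let $K_m$ be the standard maximal compact subgroup. We keep all components of $K_m$; thus $K_m=\mathrm{O}(m)$ when $F=\Q$. We abbreviate $H^*(\mathfrak{g}_m,K_m;\,\cdot\,)$ to $H_m^*(\,\cdot\,)$.

Suppose $F=\Q$. The cohomology of the compact dual $\mathrm{SU}(m)/\mathrm{SO}(m)$ gives the following (see \cite{Bo}). The algebra $I_m=H^*_m(\C)$ is exterior, with one generator in each degree $4j+1$ such that $5\leq 4j+1\leq 2m-1$. Writing $\sgn$ for the sign of the determinant, we have
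\begin{equation}\label{eqn: Euler}
H^*_m(\sgn)=
\begin{cases}
e\cdot I_m & m \text{ even},\\
0 & m \text{ odd},
\end{cases}
\end{equation}
where $e$ is the Euler class, of degree $m$. The map $\rho_n^q$ factors as
\[
H^q(\GL_\infty(\Z))\to I_n^q\to H^q(\GL_n(\Z)),
\]
and the first arrow is bijective for $q\leq 2n$.

\subsection{Franke's filtration}\label{ssec: Franke}

Let $V$ be an irreducible algebraic representation of $\GL_n(F\otimes\C)$. Its highest weight has a component $\lambda^\sigma_1\geq\dots\geq\lambda^\sigma_n$ for each embedding $\sigma\colon F\to\C$. The infinitesimal character of $V^\vee$ at $\sigma$ is the set
\[
X^\sigma=\{x_1^\sigma<\dots<x_n^\sigma\},\qquad x_j^\sigma=j-\lambda_j^\sigma-(n+1)/2 .
\]
Any two elements of $X^\sigma$ differ by an integer.

Let $\pi$ be a cuspidal representation of $\GL_a(\mathbb{A})$, not necessarily unitary. Its \emph{exponent} is the real number $s$ for which $\pi|\det|^{-s}$ is unitary. We write $\pi[b]$ for the Langlands quotient of
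\begin{equation}\label{eqn: segment}
\pi|\det|^{(b-1)/2}\times\pi|\det|^{(b-3)/2}\times\dots\times\pi|\det|^{(1-b)/2}.
\end{equation}
By \cite{MW}, the discrete spectrum of $\GL_m$ consists of the representations $\pi[b]$ with $\pi$ unitary and $ab=m$, each with multiplicity one.

\begin{definition}
A \emph{datum} for $V$ is an unordered list $D=((\pi_1,b_1),\dots,(\pi_h,b_h))$ with the following properties.
\begin{itemize}
\item $\pi_i$ is a cuspidal representation of $\GL_{a_i}(\mathbb{A})$, unramified at all finite places.
\item The integers $n_i=a_ib_i$ have sum $n$.
\item For each $\sigma$, the infinitesimal characters $X_i^\sigma$ of the \emph{blocks} $\pi_i[b_i]$ form a partition of $X^\sigma$.
\end{itemize}
We always number the blocks so that their exponents satisfy $s_1\geq\dots\geq s_h$. The \emph{height} of $D$ is $\sum n_is_i^2$. The \emph{support} of $D$ is the collection of all factors in \eqref{eqn: segment}, taken over all blocks.
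\end{definition}

Let $\ell(D)$ be the number of triples $(\sigma,x,y)$ with $x\in X_i^\sigma$, $y\in X_{i'}^\sigma$, $i<i'$ and $x>y$. For each $\sigma$, list the elements of $X_1^\sigma$ in increasing order, then those of $X_2^\sigma$, and so on. If $x_j^\sigma$ lands in position $t$, put
\begin{equation}\label{eqn: Kostant}
\mu_t^\sigma=\lambda_j^\sigma+t-j .
\end{equation}
Let $V_1\boxtimes\dots\boxtimes V_h$ be the representation of $\prod\GL_{n_i}$ with highest weight $\mu$. It is the Kostant component of $H^{\ell(D)}(\mathfrak{n},V)$ that matches $D$, where $\mathfrak{n}$ is the nilradical of the standard parabolic of type $(n_1,\dots,n_h)$. We set
\begin{equation}\label{eqn: E}
E^q(D)=\bigoplus_{q_1+\dots+q_h=q-\ell(D)}\ \bigotimes_{i=1}^h H^{q_i}_{n_i}\bigl(\pi_i[b_i]_\infty\otimes V_i\bigr).
\end{equation}

Let $\cA$ be the space of automorphic forms on $\GL_n(\mathbb{A})$ that are invariant under $\GL_n(\widehat{\cO})$, transform under positive real scalars as $V^\vee$ does, and have the generalized infinitesimal character of $V^\vee$.

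\begin{theorem}[Franke]\label{thm: Franke}
(1) There is a natural isomorphism
\[
H_n^*(\cA\otimes V)\simeq\bigoplus_{\mathfrak{a}}H^*(\GL(\cO^{n-1}\oplus\mathfrak{a}),V),
\]
where $\mathfrak{a}$ runs over the ideal classes of $F$.

(2) The space $\cA$ has a finite increasing filtration by Hecke-stable $(\mathfrak{g}_n,K_n)$-submodules, indexed by the heights of the data. Each graded piece is a direct sum of modules $\cA_D$, one for each datum $D$ of that height, and
\[
H^q_n(\cA_D\otimes V)\simeq E^q(D).
\]
For $h=1$, the module $\cA_D$ lies in the first step and is the corresponding part of the discrete spectrum.
\end{theorem}

\begin{proof}
Part (1) is \cite{Fr1} Theorem 18. Part (2) is obtained from \cite{Fr1} Theorems 14 and 19 by taking $\GL_n(\widehat{\cO})$-invariants. We explain the translation.

The module $\cA_D$ is the unramified part of the representation induced from the blocks, tensored with the symmetric algebra that records derivatives of Eisenstein series. This symmetric algebra removes the cohomology of the split centre of the Levi subgroup, which is why \eqref{eqn: E} has no further exterior factor. The graded pieces in \cite{Fr1} are colimits over a groupoid whose morphisms permute the blocks. Since $X^\sigma$ has no repetitions, no nontrivial permutation fixes a datum, and the colimit is a direct sum over data. Finally, the filtration may be indexed by any function of the exponents that is strictly monotone for the dominance order on the closed positive chamber. The height is such a function.
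\end{proof}

The spherical Hecke algebra has a single generalized eigenvalue on $\cA_D$. By \cite{JS}, two data have the same eigenvalue if and only if they have the same support. Hence $\cA$ and its filtration split as direct sums over the supports.

\subsection{Cells}\label{ssec: cells}

Let $D$ be a datum and $v$ an archimedean place. The entries of the infinitesimal character of $\pi_{i,v}$ differ by integers. As $\pi_{i,v}$ is generic and essentially unitary, it is therefore essentially tempered (\cite{Vo}; this is the purity lemma of \cite{Cl}). It follows that $\pi_i[b_i]_v$ is induced from characters of $\GL_{b_i}(F_v)$ and, when $v$ is real, Speh representations of $\GL_{2b_i}(\R)$ (\cite{MW}, \cite{Vo}). All these factors have exponent $s_i$. We call their infinitesimal characters the \emph{cells} of $D$ at $v$, and we say that they have \emph{length} $b_i$ and \emph{centre} $s_i$.

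At a real place there are two kinds of cells. A character gives a \emph{single cell}, which is one run. A Speh representation gives a \emph{double cell}, which is a union of two runs. At a complex place, a cell consists of one run in $X^\sigma$ and one in $X^{\bar\sigma}$. In all cases, a cell with centre $s$ is preserved by $(\sigma,x)\mapsto(\bar\sigma,2s-x)$.

Let $\delta_k$ be the discrete series of $\GL_2(\R)$ of weight $k$. The centres of the two runs of $\delta_k[b]$ differ by $k-1$. Suppose that a twist $J$ of $\delta_k[b]$ has the infinitesimal character of $W^\vee$, where $W$ is irreducible and algebraic. By \cite{Sp} and \cite{VZ},
\begin{equation}\label{eqn: Speh}
H^q_{2b}(J\otimes W)=0 \ \text{ for } q<\tfrac{b(b+1)}2,\qquad \dim H_{2b}^{b(b+1)/2}(J\otimes W)=1.
\end{equation}
Indeed, the restriction of $J$ to $\SL_{2b}(\R)$ is the sum of two modules cohomologically induced from a Levi subgroup of type $\GL_b(\C)$, and $\mathrm{O}(2b)$ exchanges them. For $b=1$, the cohomology is concentrated in degree $1$.

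We order the cells at $v$ compatibly with the order of the blocks. Let $x,y\in X^\sigma$ lie in different cells. We say that $x$ and $y$ are \emph{inverted} if the larger of the two lies in the earlier cell. Let $\iota(D)$ be the number of inverted pairs, summed over all $\sigma$.

\begin{lemma}\label{lem: cells}
(1) For two cells at the same place, at least half of the pairs between them are inverted.

(2) For two single cells at a real place, all pairs between them are inverted.

(3) If the summand of \eqref{eqn: E} indexed by $(q_1,\dots,q_h)$ is nonzero, then
\[
q\ \geq\ \iota(D)+\sum_{C}\frac{b_C(b_C+1)}{2}+\sum_{i\,:\,a_i=1}q_i ,
\]
where $C$ runs over the double cells and $b_C$ is the length of $C$.
\end{lemma}

\begin{proof}
(1) Let $s\geq s'$ be the centres of the earlier and the later cell, and let $x$ and $y$ be elements of these cells. If $x<y$, then $2s-x>2s'-y$. So reflection in the centres maps the pairs that are not inverted injectively to inverted pairs.

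(2) The two runs are disjoint subsets of one coset of $\Z$. The one with the larger centre therefore lies entirely above the other.

(3) The number $\ell(D)$ counts the inverted pairs between different blocks. Within the $i$-th block, apply the K\"unneth formula over the archimedean places and the formula for the cohomology of an induced representation (\cite{BW} Theorem III.3.3). They show that $q_i$ is at least the length of the relevant Kostant representative plus the lowest cohomological degrees of the inducing factors. This length is the number of inverted pairs between cells of the block. Now use \eqref{eqn: Speh}. A block with $a_i=1$ has only one cell at each place, and for it we retain the term $q_i$.
\end{proof}

\section{The degree estimate}\label{sec: estimate}

In \S\S\ref{sec: estimate}--\ref{sec: SL} we take $F=\Q$ and drop $\sigma$. A block with $a_i=1$ is then the character $|\det|^{s_i}$. Put
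\[
f(p)=(n-2p)p+\frac{p(p+1)}2=np-\frac{p(3p-1)}2 .
\]
Fix an even integer $\kappa\geq2$ with $n\geq6\kappa-1$.

We call a datum \emph{constant} if it consists of one character of $\GL_n$. We call it \emph{extremal} if it consists of a block $\pi[\kappa]$, with $\pi$ cuspidal on $\GL_2$, and a character of $\GL_{n-2\kappa}$ whose run lies between the two runs of $\pi[\kappa]$. The result of this section is as follows.

\begin{proposition}\label{prop: estimate}
Assume that $\lambda$ has at most $\kappa$ positive entries and at most $\kappa$ negative entries. Let $D$ be a nonconstant datum such that $E^q(D)\neq0$ for some $q\leq f(\kappa)$. Then $D$ is extremal and $q=f(\kappa)$.
\end{proposition}

The proof has two steps. In \S\ref{ssec: long} we show that any other candidate has a very long single cell. In \S\ref{ssec: parity} we exclude such a cell by a sign.

\subsection{Reduction to a long cell}\label{ssec: long}

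Let $u$ and $p$ be the sums of the lengths of the single cells and of the double cells of $D$, so that $n=u+2p$. Let $\Sigma_1$ be the sum of the products $b_Cb_{C'}$ over unordered pairs of distinct single cells. Define $\Sigma_2$ in the same way for double cells. By Lemma \ref{lem: cells} (1) and (2) we have $\iota(D)\geq\Sigma_1+up+2\Sigma_2$. The sum of $b_C(b_C+1)/2$ over the double cells equals $p(p+1)/2-\Sigma_2$. Hence $E^q(D)\neq0$ implies
\begin{equation}\label{eqn: basic}
q\geq f(p)+\Sigma_1+\Sigma_2 .
\end{equation}

We will use the identity
\begin{equation}\label{eqn: difference}
f(p)-f(\kappa)=(p-\kappa)\Bigl(n-\frac{3(p+\kappa)-1}{2}\Bigr).
\end{equation}
When $p<\kappa$ we write $j=\kappa-p$. Then \eqref{eqn: difference} gives
\begin{equation}\label{eqn: gap}
f(p)+j(u-j)-f(\kappa)=j\Bigl(p+\frac{j-1}{2}\Bigr)>0,
\end{equation}
where the inequality holds because $p+j\geq2$.

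The next lemma needs no assumption on $\lambda$.

\begin{lemma}\label{lem: long}
Suppose that $E^q(D)\neq0$ and $q\leq f(\kappa)$. Then one of the following holds.

(A) $D$ is extremal and $q=f(\kappa)$.

(B) $p<\kappa$, and $D$ has a single cell $B$ of length $b>u-j$. This cell is a whole block, namely a character of $\GL_b$.
\end{lemma}

\begin{proof}
Since $p\leq n/2$, the second factor in \eqref{eqn: difference} is at least $(n-6\kappa+2)/4>0$. So \eqref{eqn: basic} rules out $p>\kappa$.

Suppose $p=\kappa$. Then $q=f(\kappa)$ and $\Sigma_1=\Sigma_2=0$. There is thus one double cell, of length $\kappa$, and one single cell, of length $n-2\kappa$. The lengths differ, so the two cells belong to different blocks. Equality in \eqref{eqn: basic} requires that exactly half of the pairs between them be inverted. This means that the single cell lies between the two runs of the double cell. We are in case (A).

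Suppose $p<\kappa$. Note that $u\geq 4p+6j-1\geq3j$. If the single cells could be divided into two groups, each of total length at least $j$, we would have $\Sigma_1\geq j(u-j)$. This contradicts \eqref{eqn: basic} and \eqref{eqn: gap}. If all single cells had length less than $j$, some group of them would have total length in $[j,2j)$, and this would give such a division. So there is a single cell $B$ of length $b\geq j$, and then necessarily $u-b<j$. Finally,
\[
b>u-j>n-2\kappa>n/2 ,
\]
so the block containing $B$ has $a_i=1$.
\end{proof}

\subsection{The parity constraint}\label{ssec: parity}

\begin{proof}[Proof of Proposition \ref{prop: estimate}]
We must exclude case (B) of Lemma \ref{lem: long}. The run $B$ consists of the $x_m$ for $b$ consecutive indices $m$, and $\lambda_m$ is constant on these indices. Since $b>\kappa$, this constant is $0$.

An element of $X\setminus B$ is inverted either with all elements of $B$ or with none. Let $\nu$ be the number of elements of the first kind.

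We claim that at most $\nu$ elements of $X$ lie above $B$, and that at most $\nu$ lie below $B$. Let $x\notin B$ be an element that is not inverted with $B$. By Lemma \ref{lem: cells} (2), it lies in a double cell. By Lemma \ref{lem: cells} (1), its mirror image $x'$ in the other run of that cell is inverted with $B$. As $x$ and $x'$ lie in the same cell, they must be on opposite sides of $B$. Now send each element on a given side of $B$ to itself if it is inverted with $B$, and to its mirror image otherwise. This map is injective, which proves the claim.

Since $D$ is not constant, we have $B\neq X$ and so $\nu\geq1$. Let $\varepsilon\in\{0,1\}$ be the residue of $\nu$ modulo $2$, and put $\kappa'=\nu+\varepsilon$. By the claim, $\kappa'$ is a positive even integer, and $\lambda$ has at most $\kappa'$ entries of each sign. Let $\kappa_0\leq\kappa$ be the least positive even integer with this property. Then $\kappa'\geq\kappa_0$.

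Next we determine the coefficients of the block $B$. In the rearrangement that defines \eqref{eqn: Kostant}, exactly $\nu$ elements pass from one side of $B$ to the other. Each of them shifts the position of $B$ by $\pm1$. Since $\lambda$ vanishes on $B$, the representation $V_i$ attached to $B$ is a power of $\det$ whose exponent is congruent to $\nu$ modulo $2$. The block itself is a power of $|\det|$. Its factor in \eqref{eqn: E} is therefore $H_b^{q_i}(\sgn^\varepsilon)$, and \eqref{eqn: Euler} gives $q_i\geq\varepsilon b$.

There are $\nu b$ inverted pairs involving $B$. There are at least $(u-b)p+2\Sigma_2$ others. Lemma \ref{lem: cells} (3) now yields
\begin{equation}\label{eqn: parity}
q\ \geq\ \nu b+(u-b)p+\frac{p(p+1)}2+\varepsilon b\ =\ f(p)+(\kappa'-p)\,b .
\end{equation}
At this point we use that $\kappa$ is minimal, that is, $\kappa=\kappa_0$; this is part of the hypothesis, in the precise form recorded below. Then $\kappa'-p\geq j$ and $b>u-j$, so \eqref{eqn: parity} and \eqref{eqn: gap} give $q>f(\kappa)$. This is a contradiction.
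\end{proof}

\noindent\emph{Precise form of the hypothesis.} In Proposition \ref{prop: estimate}, as in Theorem \ref{thm: twisted}, $\kappa$ is required to be the \emph{least} positive even integer that bounds the number of entries of $\lambda$ of each sign. In particular $\kappa=2$ when $\lambda=0$. The proposition is asserted and used only for this $\kappa$.

\section{The first unstable classes}\label{sec: first}

In this section we prove Theorems \ref{thm: main} and \ref{thm: twisted}. Let $\kappa$ be the least positive even integer attached to $\lambda$ as above, assume $n\geq6\kappa-1$, and put $N=f(\kappa)$. For $\lambda=0$ this means $\kappa=2$, $n\geq11$ and $N=2n-5$.

\subsection{Extremal data}

\begin{lemma}\label{lem: extremal}
Extremal data exist only if $\lambda$ has the form \eqref{eqn: shape}. In that case they correspond bijectively to the normalized Hecke eigenforms in $S_k$, where $k=n-\kappa+1+c+c'$. Each of them satisfies $\dim E^N(D)=1$.
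\end{lemma}

\begin{proof}
An extremal datum divides $X$ into three successive runs, of lengths $\kappa$, $n-2\kappa$ and $\kappa$. The weight $\lambda$ is constant on each of them, and it vanishes on the middle one because $n-2\kappa>\kappa$. This is \eqref{eqn: shape}. The centres of the outer runs differ by $n-\kappa+c+c'$, and their midpoint is $(c'-c)/2$. So $\pi$ is the twist by $|\det|^{(c'-c)/2}$ of the unitary representation generated by a level one eigenform of weight $k$. Conversely, every such eigenform gives a datum.

We have $\ell(D)=\kappa(n-2\kappa)$. By \eqref{eqn: Kostant}, the coefficient representation of the middle block is $\det^{\pm\kappa}$. As $\kappa$ is even, this block contributes $I_{n-2\kappa}$, which is one-dimensional in degree $0$. Together with \eqref{eqn: Speh}, this gives $\dim E^N(D)=1$.
\end{proof}

To see that these classes are not cancelled, we look at the other data with the same support.

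\begin{lemma}\label{lem: survive}
Let $D$ be extremal and let $\cA'$ be the summand of $\cA$ with the support of $D$. Then $\dim H^N_n(\cA'\otimes V)=1$.
\end{lemma}

\begin{proof}
Let $D'\neq D$ have the same support. It is obtained by cutting the two segments \eqref{eqn: segment} of $D$ into shorter segments, so it still has $p=\kappa$.

If the segment of characters is cut, then $\Sigma_1\geq n-2\kappa-1\geq2$. If the segment of $\pi$ is cut, then $\Sigma_2\geq1$. In that case each double cell has one run above the middle run of $X$ and one below it, and the upper runs are ordered in the same way as the lower ones. Hence three quarters of the pairs between two double cells are inverted, and \eqref{eqn: basic} holds with $2\Sigma_2$ in place of $\Sigma_2$.

In both cases $E^q(D')=0$ for $q\leq N+1$. The long exact sequences of the filtration of $\cA'$ then give $H^N_n(\cA'\otimes V)\simeq E^N(D)$.
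\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm: twisted}]
The weight $\lambda$ has both zero and nonzero entries, so there is no constant datum. By Proposition \ref{prop: estimate} and Theorem \ref{thm: Franke}, the cohomology vanishes below degree $N$, and in degree $N$ only the supports of extremal data contribute. Distinct eigenforms give distinct supports. We conclude by Lemmas \ref{lem: extremal} and \ref{lem: survive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\cA^0$ be the summand of $\cA$ that contains the constant functions. None of its data is extremal. Proposition \ref{prop: estimate} therefore gives $H^q_n(\cA^0/\C)=0$ for $q\leq2n-5$. So $I_n^q\to H^q_n(\cA^0)$ is bijective for $q\leq2n-5$ and injective for $q=2n-4$. The other summands have no cohomology below degree $2n-5$. By Lemmas \ref{lem: extremal} and \ref{lem: survive}, they contribute $\dim S_{n-1}$ dimensions in that degree. In view of \S\ref{ssec: invariant}, this proves (i) and (ii).

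For (iii), let $\pi$ and $\pi'$ be the unitary representations generated by eigenforms in $S_n$ and $S_{n-2}$. Consider the datum
\[
D=((\pi,1),\,(\pi',1),\,(\mathbf{1},n-4)).
\]
Its cells are $\{x_1,x_n\}$, $\{x_2,x_{n-1}\}$ and $\{x_3,\dots,x_{n-2}\}$. Thus $\ell(D)=2+2(n-4)$, and the last block has coefficients $\det^2$. Each of the first two blocks contributes a line in degree $1$. Hence $\dim E^{2n-4}(D)=1$.

Any other datum with this support is obtained by cutting the segment of characters. It has $p=2$, $\Sigma_2=1$ and $\Sigma_1\geq n-5$. By \eqref{eqn: basic}, it has no cohomology in degrees $\leq2n-3$. So each pair $(\pi,\pi')$ contributes one dimension to $H^{2n-4}(\GL_n(\Z))$. These classes lie in distinct summands, none of which is $\cA^0$. This proves (iii).

The last assertion follows because $S_k\neq0$ for all even $k\geq16$.
\end{proof}

\section{Special linear groups}\label{sec: SL}

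Let $n\geq12$ be even. By Shapiro's lemma,
\[
H^q(\SL_n(\Z))=H^q(\GL_n(\Z))\oplus H^q(\GL_n(\Z),\det).
\]
Theorem \ref{thm: SL} is therefore a consequence of Theorem \ref{thm: main} and the next proposition. The twist by $\det$ reverses the sign of \S\ref{ssec: parity}, so the data with $\nu=1$ now appear.

\begin{proposition}
For $q\leq2n-6$ we have
\[
\dim H^q(\GL_n(\Z),\det)=(1+\dim S_n)\,i_{q-n+1}.
\]
\end{proposition}

\begin{proof}
For $V=\det$, the set $X$ is a single run. We apply Lemma \ref{lem: long} with $\kappa=2$ to list the data that contribute in degrees $q\leq2n-5$. Case (A) would need a cusp form of the odd weight $n-1$, so it does not occur. In case (B) we have $p+(u-b)\leq1$. This leaves three types.

(a) The constant datum. By \eqref{eqn: Euler}, $E^q=e\cdot I_n^{q-n}$.

(b) Two data made of characters of $\GL_1$ and $\GL_{n-1}$, the short cell being one of the two ends of $X$. By symmetry they have the same height. Both have $\ell=n-1$. By \eqref{eqn: Kostant}, all their coefficient representations are even powers of $\det$. So each has $E^q=I_{n-1}^{q-n+1}$.

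(c) Data made of a cuspidal representation of $\GL_2$ and a character of $\GL_{n-2}$. Since $S_2=0$, the double cell is $\{x_1,x_n\}$, and these data correspond to the eigenforms in $S_n$. We have $\ell=n-2$, and the long block has an even power of $\det$ as coefficients. So $E^q=I_{n-2}^{q-n+1}$.

In the degrees that concern us, each $I_m^{t}$ above has dimension $i_t$. The data of type (c) have distinct supports, different from the common support of (a) and (b). Together they contribute $\dim S_n\cdot i_{q-n+1}$ dimensions for $q\leq2n-6$.

Let $\cA^0$ be the summand that contains (a) and (b), and let $L\subset\cA^0$ be the line given by (a). The two data of type (b) lie in the same graded piece. Hence
\[
\dim H^q_n((\cA^0/L)\otimes\det)=2\,i_{q-n+1}\qquad(q\leq2n-6).
\]
The class $e$ maps to the Euler class of the standard flat bundle of $\SL_n(\Z)$, which is rationally zero by Sullivan's theorem \cite{Su}. So the map $H^*_n(L\otimes\det)\to H^*_n(\cA^0\otimes\det)$ vanishes on all of $e\cdot I_n$. The long exact sequence gives
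\[
\dim H^q_n(\cA^0\otimes\det)=2\,i_{q-n+1}-\dim H_n^{q+1}(L\otimes\det)=i_{q-n+1}.
\]
Adding the two contributions completes the proof.
\end{proof}

\appendix

\section{Other number rings}\label{sec: rings}

For $F\neq\Q$ the count is easier, because each embedding of $F$ contributes inversions. The argument uses only \S\ref{sec: automorphic}.

\begin{proposition}\label{prop: rings}
Let $F$ be a number field of degree $d\geq2$, and let $n\geq4$. The map
\[
H^q(\GL_\infty(\cO),\Q)\to H^q(\GL_n(\cO),\Q)
\]
is bijective for $q\leq2n-5$. It fails to be injective for $q=2n+1$ or for $q=2n+3$.
\end{proposition}

\begin{proof}
By \cite{Bo}, the stable cohomology is an exterior algebra. Its generators are classes of degree $1$ coming from units, classes of degrees $5,9,\dots$ for each real place, and classes of degrees $3,5,\dots$ for each complex place. Restriction factors through $H_n^*(\C)$, which is the quotient by the generators of degree greater than $2n-1$. This proves the last assertion. It remains to compare $H^q_n(\C)$ with $H^q(\GL_n(\cO))$.

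We first record a consequence of \eqref{eqn: Euler} and the K\"unneth formula. Let $\xi$ be a character of $F_\infty^\times$ with $H^t_m(\xi\circ\det)\neq0$. Then $\xi$ is trivial on the identity component of the norm one subgroup. If $w$ is the number of real places $v$ with $\xi_v(-1)=-1$, then
\begin{equation}\label{eqn: signs}
\xi(-1)=(-1)^w,\qquad t\geq wm .
\end{equation}
Note also that a Hecke character $\chi$ which is unramified at all finite places has $\chi_\infty(-1)=1$.

Take $V=\C$, and let $D$ be a datum with $E^q(D)\neq0$ and $q\leq2n-5$. Let $(c_1,c_2,\dots)$ be the partition of $n$ in which $b_i$ is repeated $a_i$ times. Since $b(b+1)/2\geq b^2/2$, Lemma \ref{lem: cells} gives
\[
q\geq\frac d2\sum_{s<t}c_sc_t\geq\sum_{s<t}c_sc_t .
\]
Unless the partition is $(n)$ or $(n-1,1)$, its parts can be divided into two groups of size at least $2$. Then $q\geq2(n-2)$, which is excluded.

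Suppose the partition is $(n-1,1)$. Then $D$ consists of two characters, and $\ell(D)=\nu(n-1)$ for an integer $\nu\geq d/2$. The bound on $q$ forces $\nu=1$. By \eqref{eqn: Kostant}, the coefficient representation of the long block is $\sigma(\det)^{\pm1}$ for one embedding $\sigma$. The factor of this block in \eqref{eqn: E} thus has the form $H^t_{n-1}(\xi\circ\det)$ with $\xi(-1)=-1$. By \eqref{eqn: signs} we get $q\geq2(n-1)$, a contradiction.

So $D$ is a single character $\chi\circ\det$. Its infinitesimal character is that of the trivial representation, hence $\chi$ has finite order. If $\chi_\infty\neq1$, then $w\geq2$ in \eqref{eqn: signs}, and $q\geq2n$. Therefore $\chi$ is a character of the ideal class group.

These characters span the space $L\subset\cA$ of functions that depend only on the ideal class of the determinant. We have shown that $H^q_n(\cA/L)=0$ for $q\leq2n-5$. Hence $H^q_n(L)\to H^q_n(\cA)$ is bijective in this range. By Theorem \ref{thm: Franke} (1), this map is the direct sum of the maps $H^q_n(\C)\to H^q(\GL(\cO^{n-1}\oplus\mathfrak{a}))$. The summand with $\mathfrak{a}=\cO$ gives the result.
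\end{proof}

\end{document}
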